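\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\be{\begin{equation}}
\newcommand\ee{\end{equation}}
\newcommand\p{\partial}
\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\LL{{\mathbb L}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\cV{{\mathcal V}}
\newcommand\cE{{\mathcal E}}
\newcommand\eps{\varepsilon}
\newcommand\ab{{\rm ab}}
\newcommand\carea{c_{\rm area}}
\DeclareMathOperator{\res}{Res}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Masur--Veech volumes as a BKP solution]{Masur--Veech volumes of quadratic differentials as a solution of the BKP hierarchy}
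\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find a closed formula for the Masur--Veech volumes of all strata of quadratic differentials, and prove that their generating function is a tau-function of the BKP hierarchy. The singularities of odd order correspond to the times. The zeros of even order move the point of the BKP Sato Grassmannian, which is described explicitly. We also derive a closed formula for the area Siegel--Veech constants of all strata, and hence for the sums of the Lyapunov exponents. Both results follow from a solution of the Eskin--Okounkov pillowcase ensemble up to exponentially small terms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Masur--Veech volumes measure the strata of the moduli spaces of Abelian and quadratic differentials. Together with the Siegel--Veech constants, they control the counting of geodesics on flat surfaces and the Lyapunov exponents of the Teichm\"uller flow \cite{EKZ}. Eskin and Okounkov extracted the volumes from the Hurwitz numbers of the torus \cite{EO1} and of the pillowcase \cite{EO2}, and the same problem led to the spin Hurwitz numbers \cite{EOP}. The latter are governed by the Schur Q-functions and the BKP hierarchy, and Alexandrov showed that so is the generalized Br\'ezin--Gross--Witten model \cite{A}. In this paper we show that, for quadratic differentials, the BKP hierarchy governs the volumes themselves.

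In the Abelian case the volumes and the Siegel--Veech constants are given by explicit generating series \cite{CMZ,Sau,CMSZ}. Much less is known in the quadratic case. There are closed formulas in genus zero and for the hyperelliptic components \cite{AEZ}, and the principal strata are well understood \cite{DGZZ,CMS,Kaz}. For the strata with only odd singularities there is an intersection formula \cite{CMS}, and a sum over graphs for the so-called completed volumes \cite{DGY}, see also \cite{MP}. The asymptotics for many simple poles is studied in \cite{RZ}. For a general stratum, to our knowledge, the only available method is to reconstruct a quasimodular form from its first coefficients, and in this way Goujard reached dimension 11 \cite{G2}. The problem of computing the volumes and the Siegel--Veech constants as effectively as in the Abelian case is posed in \cite{GM}.

We give closed formulas for both, for every stratum. They involve only two Laurent series $X$ and $Y$, built from the Bernoulli and the Euler numbers respectively. Theorem \ref{T1} expresses the generating function of all volumes through these series and identifies it with an explicit BKP tau-function. For instance, for the strata with a single zero it gives
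\be\label{minimal}
\Vol\cQ(4g-4)=\frac{2^{d-1}}{d!}\res X^d\left(\frac{Y'^2}{Y^2}-d^2\frac{X'^2}{X^2}\right),\qquad d=2g-1,
\ee
where
\be\label{XY0}
\log X=\int_\R\frac{\log(x-y)\,dy}{4\cosh^2(y/2)},\qquad \log Y=\int_\R\frac{\log(x-y)\,dy}{2\pi\cosh(y/2)}.
\ee
Theorem \ref{T2} obtains all area Siegel--Veech constants by differentiating the same formula with respect to two parameters.

The proof starts from the sum over partitions of \cite{EO2}. We treat it as a gas of two kinds of charges, described by a discrete Riemann--Hilbert problem in the sense of Borodin \cite{Bor}. The main observation is that, up to exponentially small terms, this matrix problem splits into two scalar ones. Several ingredients are borrowed. The determinantal formula for the averages is of the type found by Borodin and Strahov \cite{BS}, and the analysis of the Riemann--Hilbert problem follows the standard scheme of \cite{DZ,BKMM}. The series $X$, the sums over trees that deform it, and the heat-type derivative in Theorem \ref{T2} have their origin in the Abelian theory \cite{CMZ,Sau,CMSZ}. A related appearance of the BKP hierarchy is the Kontsevich model with an odd potential \cite{DFIZ,BW}.

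\bigbreak

\noindent{\bf Notation.} We write ${\bf t}=\{t_1,t_3,\dots\}$ for the odd variables, while $t_2,t_4,\dots$ are formal parameters. The symbol $\res$ denotes the coefficient of $x^{-1}$ in the expansion at infinity, and $(\cdot)_+$ is the polynomial part. For several variables we expand in the region $|x_1|\ll\dots\ll|x_n|$. Limits and estimates of formal series are understood coefficientwise.

\subsection{Organization of the paper}
In Section \ref{S2} we attach a BKP tau-function to any pair of series $X,Y$. Section \ref{S3} recalls how the volumes arise from pillowcase covers. The pillowcase ensemble is solved in Section \ref{S4}. In Section \ref{S5} we prove the formula for the volumes, and Section \ref{S6} treats the Siegel--Veech constants.

\section{Neutral fermions and a family of BKP tau-functions}\label{S2}

In this section we construct the tau-functions which appear in the main theorem. Our conventions are those of \cite{A}.

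The neutral fermions satisfy $\{\phi_j,\phi_l\}=(-1)^j\delta_{j+l,0}$, and $\phi(z)=\sum_j\phi_jz^j$ has the vacuum two-point function $\frac{z_1-z_2}{2(z_1+z_2)}$. Let $\chi(z)$ and $\eta(z)$ be the odd and the even part of $\phi(z)$. For odd $k$, the bosonic operator $J_k$ is the coefficient of $z^{-k}$ in $\chi(z)\eta(z)$. Any element ${\mathsf G}=\exp\sum_{j>l\geq0}a_{jl}\phi_j\phi_l$ defines a point of the big cell of the BKP Sato Grassmannian and a tau-function
\[
\tau({\bf t})=\langle0|e^{\sum t_kJ_k}{\mathsf G}|0\rangle.
\]
The correlators $\langle0|\cdots{\mathsf G}|0\rangle$ obey Wick's theorem. The two-point function differs from the vacuum one by an antisymmetric power series in $z_1^{-1},z_2^{-1}$. Its coefficients are the $a_{jl}$ up to nonzero constants, so this series can be arbitrary.

Let $X,Y$ be two series of the form $x+O(1)$ in the variable $x^{-1}$, and put
\be\label{A}
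A(x_1,x_2)=\frac{Y(x_1)+Y(x_2)}{2\sqrt{Y(x_1)Y(x_2)}\,(x_1-x_2)}.
\ee

\begin{proposition}\label{PBKP}
There is a BKP tau-function $\tau_{X,Y}$ with $\tau_{X,Y}({\bf 0})=1$ and
\be\label{cycles}
\frac{\p^n\log\tau_{X,Y}}{\p t_{k_1}\cdots\p t_{k_n}}\Big|_{{\bf t}={\bf 0}}
=-\frac1n\res\prod_{i=1}^nX(x_i)^{k_i/2}\sum_{\pi\in S_n}\prod_{j=1}^{n/2}\frac{A(x_{\pi(2j-1)},x_{\pi(2j)})}{x_{\pi(2j)}-x_{\pi(2j+1)}}
\ee
for even $n$, where $\pi(n+1)=\pi(1)$. The derivatives of odd order vanish at ${\bf t}={\bf 0}$. The corresponding point of the Grassmannian has the two-point function
\be\label{twopt}
\Psi(x_1)\Psi(x_2)\frac{\big(\sqrt{Y(x_1)}-\sqrt{Y(x_2)}\big)^2}{2(x_1-x_2)},\qquad \Psi=\sqrt{\frac{X}{X'Y}},
\ee
where $X(x_i)=z_i^2$ and $\sqrt{Y(x_i)}=z_i+\dots$.
\end{proposition}

\begin{proof}
The ratio of \eqref{twopt} to the vacuum two-point function is a symmetric power series in $z_1^{-1},z_2^{-1}$, equal to $1$ at $z_2=-z_1$. Hence the difference of the two functions is an antisymmetric power series, and \eqref{twopt} comes from some ${\mathsf G}$.

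Put $e_i=\sqrt{X/X'}\,(x_i)$. Separating the parities, we get
\[
\langle\eta(z_1)\eta(z_2)\rangle=e_1e_2A(x_1,x_2),\qquad\langle\chi(z_1)\chi(z_2)\rangle=-\frac{e_1e_2}{x_1-x_2},\qquad\langle\chi(z_1)\eta(z_2)\rangle=0.
\]
Since $dx=e^2dX/X$, the coefficient of $z^{-k}$ in $e^2f(x)$ equals $\res X^{k/2}f$. By Wick's theorem, the connected correlator of $J_{k_1},\dots,J_{k_n}$ is the sum over the cycles in which the two types of contractions alternate. Each cycle contributes the product in \eqref{cycles} with a minus sign, and is represented by $n$ permutations.
\end{proof}

\section{Volumes and pillowcase covers}\label{S3}

In this section we fix the normalization of the volumes and express them through sums over partitions, following \cite{EO2,G2}.

\subsection{Generating function}
Let ${\bf k}=(k_1,\dots,k_n)$ be positive integers with $\sum(k_i-2)=4g-4$. The stratum $\cQ(k_1-2,\dots,k_n-2)$ consists of the quadratic differentials of genus $g$ which have labeled singularities of orders $k_i-2$ and are not squares of Abelian differentials. Its dimension is $d=\frac12\sum k_i$. The number of its points tiled by at most $2L$ squares of side $1/2$, weighted by $1/|\Aut|$, is asymptotic to $\Vol\cQ\cdot L^d/2d$. This fixes the standard normalization of the volume. We put
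\be\label{V}
\cV({\bf k})=\frac{(d-1)!\,k_1\cdots k_n}{2^{d+2}}\Vol\cQ(k_1-2,\dots,k_n-2),
\ee
and $\cV({\bf k})=0$ if there is no such stratum. Our main object is
\be\label{F}
F=\sum_{n\geq1}\frac1{n!}\sum_{k_1,\dots,k_n\geq1}\cV({\bf k})\,t_{k_1}\cdots t_{k_n}.
\ee

\subsection{Sums over partitions}
The pillowcase is the quotient of the torus $\C/\Z[i]$ by $\pm1$. A {\em cover of type ${\bf k}$} has the following ramification. Over the corner $0$ it has a labeled point of index $k_i$ for each odd $k_i$. All other points over the four corners have index $2$. For each even $k_i$ there is an additional branch point, over which lies a labeled point of index $k_i/2$. There is no other ramification.

Suppose that $r$ of the $k_i$ are even. The connected covers on which $dz^2$ is not a square form $2^r$ translates of a sublattice of index $4^d$ in the lattice of square-tiled surfaces. Therefore, the number of those of degree at most $L$ is asymptotic to $2^r4^{-d}\Vol\cQ\cdot L^d/2d$ \cite{EO2,G2}. We give a cover the weight $e^{-\hbar\deg/2}/|\Aut|$ times the product of the indices of its labeled points. Then the total weight is asymptotic to $2\cV({\bf k})\hbar^{-d}$ as $\hbar\to0^+$.

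Let $\delta_j$ be the specialization $p_i=\delta_{i,j}$ of the power sums, and let $p_k^\perp=k\,\p/\p p_k$. In terms of the Schur functions, put
\begin{gather*}
w(\lambda)=\frac{s_\lambda(\delta_2)^4}{s_\lambda(\delta_1)^2},\qquad
H(\lambda)=\sum_{m\geq1}t_{2m}\hbar^{m+1}\frac{(p_m^\perp s_\lambda)(\delta_1)}{s_\lambda(\delta_1)},\\
G(\lambda)=\frac{1}{s_\lambda(\delta_2)}\Big(\exp\Big(\sum_{k\text{ odd}}t_k\hbar^{k/2}p_k^\perp\Big)s_\lambda\Big)(\delta_2).
\end{gather*}
Let $\langle\cdot\rangle$ and $\langle\cdot\rangle_\ab$ be the normalized averages over partitions with the weights $e^{-\hbar|\lambda|/2}w(\lambda)$ and $e^{-\hbar|\lambda|}$ respectively. By the Frobenius formula, $\log\langle Ge^{H/\hbar}\rangle$ counts all connected covers.

The covers on which $dz^2$ is a square are those which lift to the torus. Such a cover has two lifts, and each additional branch point has two preimages on the torus. Subtracting these covers, we get
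\be\label{start}
2F=\lim_{\hbar\to0}\Big(\log\langle Ge^{H/\hbar}\rangle-\frac12\log\langle e^{2H/\hbar}\rangle_\ab\Big).
\ee
The covers without labeled points always lift, so that
\be\label{eta}
\sum_\lambda q^{|\lambda|}w(\lambda)=\prod_{n\geq1}(1-q^{2n})^{-1/2}.
\ee

\section{Pillowcase ensemble}\label{S4}

In this section we compute the averages for the weight $w$ in an arbitrary formal potential.

\subsection{Maya diagrams}
Let $\LL=\hbar(\Z+\frac12)$, and let $\LL_-$ be its negative part. We call $\eps(s)=\sin(\pi s/\hbar)=\pm1$ the {\em class} of $s\in\LL$. A partition $\lambda$ and a charge $N\in\Z$ define the Maya diagram $S=\{\hbar(\lambda_i-i+\frac12+N)\}_{i\geq1}$. We use the regularized sums
\[
{\sum_{s\in S}}'=\sum_{s\in S\setminus\LL_-}-\sum_{s\in\LL_-\setminus S}
\]
and the corresponding products $\prod'$. Consider the entire functions
\[
\Phi_\pm(x)=\frac{2^{-x/2\hbar}}{\Gamma\big(\frac x{2\hbar}+\frac12\pm\frac14\big)}\ {\prod_{s\in S,\ \eps(s)=\pm1}}'\ \frac{x-s}{2\hbar},
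\]
and put $\Phi=\Phi_+\Phi_-$ and $R=R_S=\Phi_-/\Phi_+$. Then $R_S\sim(x/2\hbar)^{\deg S}$, where $\deg S=\frac12-\sum'\eps(s)$. Adding a point $s$ multiplies $R_S$ by $(\frac{x-s}{2\hbar})^{-\eps(s)}$. Hence the rule
\be\label{add}
w(\LL_-)=1,\qquad w(S\cup\{s\})=\frac1\pi\,w(S)\,R_S(s)^{-2\eps(s)}
\ee
consistently defines a weight of any Maya diagram.

\begin{lemma}\label{Lw}
We have $\deg S=\frac12$ if and only if $N$ is even and $w(\lambda)\neq0$. In this case $w(S)=w(\lambda)$.
\end{lemma}

\begin{proof}
Both $\deg S$ and $w(S)$ are invariant under the shift by $2\hbar$, so we can take $N=0$. Let $M$ be large and even, and let $b_i=\lambda_i-i+M$ for $i\leq M$. The Jacobi--Trudi formula gives $s_\lambda(\delta_1)=\Delta(b)/\prod b_i!$, where $\Delta$ is the Vandermonde determinant.

The columns of the Jacobi--Trudi determinant for $s_\lambda(\delta_2)$ span the functions of $b$ which, on each parity class, are equal to a polynomial of degree less than $M/2$ divided by $2^{\lfloor b/2\rfloor}\lfloor b/2\rfloor!$. So $s_\lambda(\delta_2)\neq0$ exactly when half of the $b_i$ are even, and then
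\be\label{JT}
s_\lambda(\delta_2)=\pm{\rm const}_M\frac{\Delta(b_{\rm even})\Delta(b_{\rm odd})}{\prod2^{\lfloor b_i/2\rfloor}\lfloor b_i/2\rfloor!}.
\ee
Thus $w(\lambda)$ is proportional to
\[
\prod_{i<j}|b_i-b_j|^{2(-1)^{b_i-b_j}}\prod_i\Big(\frac{b_i!}{4^{\lfloor b_i/2\rfloor}\lfloor b_i/2\rfloor!^2}\Big)^2.
\]
Move one point within its class and let $M\to\infty$. The change of the second product tends to $1$, and the change of the first one tends to that prescribed by \eqref{add}.
\end{proof}

For a diagram of degree $\frac12$ let us introduce
\begin{align*}
\xi_j&=\hbar{\sum_{s\in S}}'s^j,&X_\xi&=x\exp\Big(-\sum_{j\geq0}\xi_jx^{-j-1}\Big),\\
\bar\xi_j&={\sum_{s\in S}}'\eps(s)s^j,&R_{\bar\xi}&=x^{1/2}\exp\Big(\sum_{j\geq1}\frac{\bar\xi_j}{jx^j}\Big).
\end{align*}
The first line makes sense for any $S$.

\begin{lemma}\label{Lobs}
The coefficients of $H$ are polynomials in $\hbar,\xi$, and those of $G$ are polynomials in $\hbar,\xi,\bar\xi$. At $\hbar=0$ they are given by
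\be\label{H0}
H=-\sum_m\frac{t_{2m}}m\res X_\xi^m,
\ee
\be\label{G0}
\frac{\p^nG}{\p t_{k_1}\cdots\p t_{k_n}}\Big|_{{\bf t}={\bf 0}}=\sum_{\eps\in\{\pm1\}^n}\res\prod_iX_\xi(x_i)^{k_i/2}R_{\bar\xi}(x_i)^{\eps_i}\det\Big(\frac{{\bf 1}_{\eps_i\neq\eps_j}}{x_i-x_j}\Big).
\ee
\end{lemma}

\begin{proof}
By the Murnaghan--Nakayama rule, $p_k^\perp$ is the sum of all moves $s\mapsto s-k\hbar$ of one point of $S$. For $\delta_1$ this gives the classical formula of Frobenius
\be\label{Frob}
\frac{(p_m^\perp s_\lambda)(\delta_1)}{s_\lambda(\delta_1)}=-\frac1{m\hbar}\res\frac{\Phi(x-m\hbar)}{\Phi(x)}.
\ee

For odd $k$ a move changes the class $\eps$ of the point. Up to a constant, it multiplies the right hand side of \eqref{JT} by the residue at $x=s$ of the rational function $\Phi_{-\eps}(x-k\hbar)/\Phi_\eps(x)$. All poles of this function are points of $S$ of class $\eps$. The move also divides $\Phi_\eps$ by $x-s$ and multiplies $\Phi_{-\eps}$ by $x-s+k\hbar$. Only the sequences of moves with equally many points of each class contribute, and for them these linear factors form two Cauchy determinants. Hence
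\be\label{exact}
\frac{(p_{k_1}^\perp\cdots p_{k_n}^\perp s_\lambda)(\delta_2)}{s_\lambda(\delta_2)}=\sum_\eps\res\prod_i\frac{\Phi_{-\eps_i}(x_i-k_i\hbar)}{\Phi_{\eps_i}(x_i)}\det\Big(\frac{{\bf 1}_{\eps_i\neq\eps_j}}{x_i-k_i\hbar-x_j}\Big).
\ee
The constant in each summand does not depend on $\lambda$, and is fixed by the terms in which $n$ distinct points $s_j$ are moved. By Cramer's rule such a term is the determinant of the Lagrange interpolation functions $\Phi_{\eps_j}(x)/((x-s_j)\Phi_{\eps_j}'(s_j))$, extended by zero to the other class and evaluated at the points $s_i-k_i\hbar$. This agrees with \eqref{exact}.

The residues are translation invariant, so \eqref{Frob} holds for any charge and \eqref{exact} for any even charge. It remains to substitute
\begin{gather*}
\frac{\Phi_{-\eps}(x-k\hbar)}{\Phi_\eps(x)}=\big(R(x)R(x-k\hbar)\big)^{\eps/2}\Big(\frac{\Phi(x-k\hbar)}{\Phi(x)}\Big)^{1/2},\\
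\hbar^k\frac{\Phi(x-k\hbar)}{\Phi(x)}=\prod_{j=1}^k\Big(x+\frac\hbar2-j\hbar\Big){\prod_{s\in S}}'\Big(1-\frac{k\hbar}{x-s}\Big)=X_\xi^k+O(\hbar),
\end{gather*}
and $\sqrt{2\hbar}\,R=R_{\bar\xi}+O(\hbar)$.
\end{proof}

Consider the potential $V(x)=x-\sum_{j\geq0}\gamma_jx^j$ with formal parameters $\gamma_j$. Let $\omega=V^{-1}$ be the inverse function, and put
\[
a=e^{-V/2},\qquad\nu=\frac{a^2}{1+a^2},\qquad W(S)=w(S){\prod_{s\in S}}'a(s).
\]
We write
\[
\langle f\rangle_V^{(j)}=\sum_{\deg S=j}W(S)f(S)\Big/\sum_{\deg S=1/2}W(S),\qquad\langle f\rangle_V=\langle f\rangle_V^{(1/2)}.
\]
Since $\sum's=\hbar(|\lambda|+N^2/2)$, for $V=x$ the partition is independent of the charge, and $\langle\cdot\rangle_V$ extends $\langle\cdot\rangle$. In the same way we extend $\langle\cdot\rangle_\ab$ to all Maya diagrams, with the weight $\prod'a(s)^2$. In this ensemble the sites are occupied independently, with the probabilities $\nu(s)$. The two partition functions are
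\[
Z(V)=\langle e^{\gamma\cdot\xi/2\hbar}\rangle,\qquad Z_\ab(V)=\langle e^{\gamma\cdot\xi/\hbar}\rangle_\ab.
\]

All sums below converge for fixed $\hbar$. Indeed, a diagram with $\sum's=\hbar E$ differs from $\LL_-$ at $O(\sqrt E)$ sites. Hence, at distance at least $\hbar/4$ from $\LL$, we have $|R_S(x)|^{\pm1}\leq e^{o(E)}(1+|x|)^{\pm\deg S}$. By \eqref{eta}, $w(S)\leq e^{o(E)}$ in degree $\frac12$. The same bound in degrees $-\frac12$ and $\frac32$ follows from \eqref{add}, if we remove one point of size $O(\sqrt E)$.

\subsection{Riemann--Hilbert problem}
We will use two probability densities on $\R$,
\be\label{dens}
\rho(y)=\frac1{4\cosh^2(y/2)},\qquad\sigma(y)=\frac1{2\pi\cosh(y/2)}.
\ee
Their moment generating functions are $\pi z/\sin\pi z$ and $1/\cos\pi z$. For $x\notin\R$ put
\be\label{B}
B(x)=\exp\Big(\frac12\int_\R\log(x-y)\,\sigma(V(y))V'(y)\,dy\Big)\sim x^{1/2}.
\ee
Let $\Omega=\{|{\rm Im}\,x|\geq2+|{\rm Re}\,x|\}$. For functions on $\Omega$ we write $\approx$ if their difference is $O(e^{-1/\hbar})$ times a polynomial bound in the arguments, and the same holds for each coefficient of its asymptotic expansion at infinity.

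Let
\[
\kappa(x)=\cot\Big(\frac{\pi x}{2\hbar}+\frac\pi4\Big),\qquad T(x)=\begin{pmatrix}1&a/\kappa\\-a\kappa&1\end{pmatrix}.
\]
We call a meromorphic row $f=(f_1,f_2)$ {\em admissible} if it has the following three properties. Away from $\LL$ we have $f_1=O(|x|^{-3/2})$ and $f_2=O(|x|^{-1/2})$. Outside $\LL$ the row has only finitely many simple poles, which lie in $\Omega$. On $\LL$ its only singularities are simple poles with
\be\label{rescond}
\mathop{\rm res}_{x=s}f_1=\frac{2\hbar}\pi a(s)f_2(s)\ \ \text{for }\eps(s)=-1,\qquad\mathop{\rm res}_{x=s}f_2=\frac{2\hbar}\pi a(s)f_1(s)\ \ \text{for }\eps(s)=1.
\ee
By \eqref{rescond}, the row $fT$ is regular on $\LL$.

\begin{lemma}\label{LRH}
For small $\hbar$ an admissible row is determined by its polar parts in $\Omega$. If the only such polar part is $(\beta_1,\beta_2)/(u-x)$, then
\be\label{model}
\frac{f_1-f_2}{B(x)}\approx\frac{\beta_1-\beta_2}{B(u)(u-x)},\qquad
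(f_1+f_2)B(x)\approx\frac{(\beta_1+\beta_2)B(u)}{u-x}+\frac{\beta_1-\beta_2}{B(u)}.
\ee
\end{lemma}

\begin{proof}
We work with finitely many $\gamma_j$ and to a fixed order in them. Let $\varsigma$ be the sign of ${\rm Im}\,x$. Away from the real line $\kappa=-i\varsigma+O(e^{-\pi|{\rm Im}\,x|/\hbar})$, so $T$ is close to a matrix with the constant eigenvectors $(1,\pm1)$ and the eigenvalues $1\pm i\varsigma a$. Since $\int_x^\infty\sigma(V)V'dy=\frac2\pi\arctan a(x)$, the boundary values of $B$ satisfy
\be\label{jump}
\frac{B(x+i0)}{B(x-i0)}=\frac{1+ia(x)}{1-ia(x)}.
\ee

Consider the contour $\Sigma=\{|{\rm Im}\,x|=1+|{\rm Re}\,x|\}$. Put
\[
h_\pm=\begin{cases}\dfrac{(fT)_1\pm(fT)_2}{1\pm i\varsigma a}\,B^{\pm1}&\text{between the two components of }\Sigma,\\[8pt](f_1\pm f_2)B^{\pm1}&\text{elsewhere.}\end{cases}
\]
In the first region $h_\pm$ is holomorphic by \eqref{rescond} and \eqref{jump}, and grows polynomially. Its jump on $\Sigma$ is a linear combination of $f_1$ and $f_2$ with the coefficients $O(e^{-3|{\rm Im}\,x|/\hbar})$. By Liouville's theorem, $h_\pm$ is the sum of its polar parts, the Cauchy integral of its jump, and a polynomial. The growth conditions along the imaginary axis show that this polynomial is zero for $h_-$, and is the constant $-\lim xh_-(x)$ for $h_+$.

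If the jumps are omitted, we get the row $f^0$ given by the right hand sides of \eqref{model}, summed over the poles. Therefore, on $\Sigma$ we have $f=f^0+{\mathcal K}f$ for a linear operator ${\mathcal K}$. The Cauchy operator is bounded on $L^2(\Sigma)$, so the norm of ${\mathcal K}$ on $L^2(\Sigma,e^{-|x|}|dx|)$ is $O(e^{-1/\hbar})$. This proves the uniqueness, and shows that all moments of the jumps are $O(e^{-1/\hbar})\|f^0\|$. Substituting back into the Cauchy integrals, we get \eqref{model} together with its expansion in $x$. The expansion in $u$ is covered as well, because $f^0$ has an asymptotic expansion in $u$ in the same weighted space.
\end{proof}

\subsection{Averages}
Let us introduce
\begin{gather*}
K_1(u,x)=\frac{\langle R(u)/R(x)\rangle_V}{u-x},\\
K_2(u,x)=\frac1{2\hbar}\big\langle R(u)R(x)\big\rangle_V^{(-1/2)},\qquad K_3(u,x)=\frac1{2\hbar}\Big\langle\frac1{R(u)R(x)}\Big\rangle_V^{(3/2)}.
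\end{gather*}

\begin{proposition}\label{Pav}
Let $A$ be given by \eqref{A} with $Y=B^2$. For small $\hbar$
\be\label{Giam}
\det\Big(\frac1{u_i-v_j}\Big)\Big\langle\prod_{i=1}^r\frac{R(u_i)}{R(v_i)}\Big\rangle_V=\det\big(K_1(u_i,v_j)\big),
\ee
\be\label{K}
K_1(u,v)\approx A(u,v)+\frac1{2B(u)B(v)},
\ee
\be\label{Szego}
\log\frac{Z(V)}{Z_\ab(V)^{1/2}}=\frac14\iint\log\frac{\omega(y)-\omega(y')}{y-y'}\,\sigma(y)\sigma(y')\,dy\,dy'+O(e^{-1/\hbar}).
\ee
\end{proposition}

\begin{proof}
Let $\theta=\prod_iR(u_i)/\prod_{j\geq2}R(v_j)$ and $\vartheta(x)=\prod_{j\geq2}(v_j-x)/\prod_i(u_i-x)$. Adding a point $s$ multiplies $\theta$ by $(2\hbar\vartheta(s))^{\eps(s)}$. Consider the row
\[
f_1=\vartheta(x)\langle\theta/R(x)\rangle_V,\qquad f_2=\frac1{2\hbar}\langle\theta R(x)\rangle_V^{(-1/2)}.
\]
Only the diagrams containing $s$ contribute to its residue at $s$. Removing $s$ from them and using \eqref{add}, we get \eqref{rescond}, so the row is admissible. The same computation shows that both rows of
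\be\label{bK}
{\bf K}(u,x)=\begin{pmatrix}K_1(u,x)&K_2(u,x)\\K_3(u,x)&-K_1(x,u)\end{pmatrix}
\ee
are admissible. The polar part of ${\bf K}$ in $\Omega$ is the identity matrix divided by $u-x$.

By the uniqueness in Lemma \ref{LRH}, $f_1$ is the linear combination of the functions $K_1(u_i,x)$ with the same polar parts. For $x=v_1$ this is the expansion of the right hand side of \eqref{Giam} along the first column, and \eqref{Giam} follows by induction on $r$. Formula \eqref{model} gives \eqref{K}, and also
\be\label{K23}
K_2(x,x)+K_3(x,x)\approx2B'(x)/B(x).
\ee

Let $p(s)=\langle{\bf 1}_{s\in S}\rangle_V$, and consider $\Lambda(x)=\kappa(x)K_2(x,x)-K_3(x,x)/\kappa(x)$. This function has simple poles on $\LL$. By \eqref{add}, for $s$ of either class, one of its terms has the residue $p/a$ and the other one has the residue $-a(1-p)$. Since $a/(1+a^2)=\pi\sigma(V)$, the residue of $\pi\sigma(V)\Lambda$ at $s$ equals $p(s)-\nu(s)$. Therefore,
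\[
\frac\p{\p\gamma_j}\log\frac Z{Z_\ab^{1/2}}=\frac12\sum_{s\in\LL}s^j\big(p(s)-\nu(s)\big)=\frac1{4i}\int_{\p\Omega}x^j\sigma(V(x))\Lambda(x)\,dx,
\]
where the contour encircles $\R$ counterclockwise. On this contour \eqref{K23} allows us to replace $\Lambda$ with $-2i\varsigma B'/B$. After that we move the contour to the real line and symmetrize the principal value integral. Up to $O(e^{-1/\hbar})$ the result is
\[
\frac14\iint\frac{x^j/V'(x)-y^j/V'(y)}{x-y}\,\sigma(V(x))\sigma(V(y))\,dV(x)\,dV(y).
\]
As $\p\omega/\p\gamma_j=\omega^j/V'(\omega)$, this is the derivative of the right hand side of \eqref{Szego}. Both sides of \eqref{Szego} vanish at $\gamma=0$.
\end{proof}

\section{Generating function of the volumes}\label{S5}

In this section we pass from a fixed potential to the nonlinear weight $e^{H/\hbar}$ and evaluate the limit \eqref{start}.

\subsection{Stationary phase}
We need the following standard form of the formal stationary phase expansion.

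\begin{lemma}\label{LSP}
Let $\langle\cdot\rangle$ be a linear functional depending on a small parameter $h$, such that for every polynomial $\theta(\bar\xi)$
\[
\langle\theta e^{\gamma\cdot\xi/h}\rangle=e^{P(\gamma)/h}\cE_\gamma(\theta).
\]
Assume that the series $P$ and $\cE_\gamma(\theta)$ have limits as $h\to0$, and that $\cE_0(1)\to1$. Let $H(\xi)$ and $G(\xi,\bar\xi)-1$ be power series in the $t_k$ without constant term, whose coefficients are polynomials in their arguments and in $h$. Then
\[
\log\langle Ge^{H/h}\rangle=\frac{P(\gamma)+H(\xi)-\gamma\cdot\xi}h-\frac12\log\det(1-P''H'')+\log\cE_\gamma\big(G(\xi,\cdot)\big)+o(1),
\]
where the right hand side is evaluated at the solution of $\xi=P'(\gamma)$, $\gamma=H'(\xi)$.
\end{lemma}

\begin{proof}
The average is obtained by applying $e^{h\,\p_\gamma\cdot\p_\xi}$ to $e^{(P(\gamma)+H(\xi))/h}\cE_\gamma(G(\xi,\cdot))$ and putting $\gamma=\xi=0$. Its logarithm is a sum over connected graphs, finite in each order in the $t_k$. An edge has the weight $h$, a vertex $P$ or $H$ has the weight $h^{-1}$, and a vertex $\log\cE$ has the weight $1$. The trees without vertices $\log\cE$ give the first term, and the one-loop graphs without them give the second term. The trees with one such vertex give the third term. All other graphs are $O(h)$.
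\end{proof}

\subsection{Closed formula and BKP tau-function}
Let $X(x)$ and $\omega(y)$ be the solution of the equations
\be\label{saddle}
\log X(x)=\int_\R\log\big(x-\omega(y)\big)\rho(y)\,dy,\qquad\omega(y)=y+2\sum_{m\geq1}t_{2m}(X^m)_+\big(\omega(y)\big).
\ee
Here the logarithm is expanded in powers of $x^{-1}$. The solution is found by iteration, as a power series in the parameters $t_{2m}$. In each order $\omega$ is a polynomial in $y$, so only the moments of $\rho$ are involved. Put
\be\label{Y}
\log Y(x)=\int_\R\log\big(x-\omega(y)\big)\sigma(y)\,dy,
\ee
and introduce two Hankel matrices with the indices $j,l\geq0$,
\be\label{Hankel}
M_{jl}=\int_\R\omega(y)^{j+l}\omega'(y)\rho(y)\,dy,\qquad U_{jl}=2\sum_{m\geq1}m\,t_{2m}\res\frac{X^m}{x^{j+l+2}}.
\ee
In each order in the parameters, $U$ has finitely many nonzero entries.

\begin{theorem}\label{T1}
The generating function \eqref{F} of the Masur--Veech volumes of all strata of quadratic differentials is
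\be\label{main}
F=\log\tau_{X,Y}({\bf t})+\frac18\iint\log\frac{\omega(y)-\omega(y')}{y-y'}\,\sigma(y)\sigma(y')\,dy\,dy'-\frac18\log\det(1+MU),
\ee
where $\log\tau_{X,Y}$ is given by \eqref{cycles}. In particular, $e^F$ is a tau-function of the BKP hierarchy in the variables ${\bf t}$, identically in the parameters $t_2,t_4,\dots$.
\end{theorem}

\begin{proof}
Put $P=\hbar\log Z_\ab$. We apply Lemma \ref{LSP}, with $2H$ in place of $H$, to both terms of \eqref{start}. For the second term $h=\hbar$ and $\cE=1$. For the first one $h=2\hbar$ and
\be\label{E}
\cE_\gamma(\theta)=\frac{Z(V)}{Z_\ab(V)^{1/2}}\langle\theta\rangle_V.
\ee
The coefficients of the products $\prod R_{\bar\xi}(u_i)/R_{\bar\xi}(v_i)$ span all polynomials in $\bar\xi$, so $\cE_\gamma$ has a limit by Proposition \ref{Pav}. The two terms have the same critical point, and the contributions of order $\hbar^{-1}$ cancel exactly. We obtain
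\be\label{step}
2F=-\frac14\log\det(1-2P''H'')+\log\cE_\gamma\big(G(\xi,\cdot)\big),
\ee
where now $\hbar=0$.

In this limit
\[
\frac{\p P}{\p\gamma_j}=\int_\R x^j\big(\nu(x)-{\bf 1}_{x<0}\big)dx=\int_\R\frac{\omega(y)^{j+1}}{j+1}\rho(y)\,dy.
\]
Hence $\xi=P'$ is the first equation of \eqref{saddle} for $X=X_\xi$, and $P''=M$. By \eqref{H0}, $\gamma=2H'$ means that $\sum\gamma_jx^j=2\sum t_{2m}(X^m)_+$, which is the second equation of \eqref{saddle}. Also $2H''=-U$. The expansion of $B^2$ at infinity is the series \eqref{Y}. Thus the determinant in \eqref{step} and formula \eqref{Szego} give the last two terms of \eqref{main}. It remains to show that $\langle G(\xi,\cdot)\rangle_V\to\tau_{X,Y}^2$.

The determinant in \eqref{G0} is a product of two Cauchy determinants. By \eqref{Giam} and \eqref{K}, the averaging removes the factors $R_{\bar\xi}$ and replaces the entries with $\eps_i=1$, $\eps_j=-1$ by $K(x_i,x_j)$, where $K$ is the right hand side of \eqref{K}. The logarithm selects the $n$-cycles in the expansion of the determinant, and the signs $\eps_i$ alternate along such a cycle. A cycle together with the signs is represented by $n/2$ permutations. So we get twice the right hand side of \eqref{cycles}, with $K$ in place of $A$.

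Finally, the term $1/(2B(u)B(v))$ of $K$ does not contribute. Its occurrences cut a cycle into chains. Each chain has the factor $1/B$ at both ends and an odd number of antisymmetric factors in between. Reversing the chain which contains $x_1$ is a sign-reversing involution.
\end{proof}

\subsection{Examples}
When all $t_{2m}$ vanish, $\omega(y)=y$, and we get the series \eqref{XY0},
\[
X=x\exp\Big(-\frac{\pi^2}{6x^2}-\frac{7\pi^4}{60x^4}-\dots\Big),\qquad Y=x\exp\Big(-\frac{\pi^2}{2x^2}-\frac{5\pi^4}{4x^4}-\dots\Big).
\]
With these series, the right hand side of \eqref{cycles} is $\cV({\bf k})$ for any stratum with odd singularities. The coefficients of $t_{2d}$ and of $t_1t_{4g-1}$ in \eqref{main} give the following.

\begin{corollary}
The volume of $\cQ(4g-4)$ is given by \eqref{minimal}, and
\[
\Vol\cQ(4g-3,-1)=\frac{2^{2g+1}}{(4g-1)(2g-1)!}\res\frac{X^{2g}}{\sqrt{XY}}.
\]
\end{corollary}

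These formulas give zero for the empty strata $\cQ(4)$ and $\cQ(1,-1)$, and then
\[
\Vol\cQ(8)=\tfrac{10}{27}\pi^4,\qquad\Vol\cQ(5,-1)=\tfrac{28}{135}\pi^4.
\]
To the first order in $t_4$ we have $\omega=y+2t_4(y^2-\pi^2/3)$, and \eqref{cycles} with $n=2$ yields
\[
\Vol\cQ(2,-1^2)=\tfrac43\pi^2,\qquad\Vol\cQ(2,1^2)=\tfrac2{15}\pi^4,\qquad\Vol\cQ(3,2,-1)=\tfrac{10}{27}\pi^4.
\]
All these values agree with \cite{G2}.

The Hirota equations give polynomial relations between the volumes. If the subscripts denote derivatives in the times, the first of them is
\[
F_{111111}+30F_{11}F_{1111}+60F_{11}^3-5F_{1113}-30F_{11}F_{13}-5F_{33}+9F_{15}=0.
\]

\section{Siegel--Veech constants}\label{S6}

In this section we show that a small deformation of \eqref{main} contains the area Siegel--Veech constants.

For a surface of area one, consider the total area of its maximal cylinders of circumference at most $L$, in all directions. The mean value of this quantity over a stratum equals $\carea\pi L^2$. Let $C$ be the series \eqref{F} with $\cV({\bf k})$ replaced by $\carea\cV({\bf k})$.

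\subsection{Rings}
By a {\em ring} of a pillowcase cover we mean a closed geodesic of length $2$ lying over the top edge of the pillowcase, that is, over the horizontal edge which does not contain the corner $0$. Let $r_{\rm sep}$ and $r_{\rm ns}$ be the numbers of separating and of nonseparating rings.

\begin{lemma}\label{Lring}
The mean value of $r_{\rm ns}+r_{\rm sep}/4$ over the weighted covers in a stratum tends to $\carea$ as $\hbar\to0$.
\end{lemma}

\begin{proof}
We refine the argument of \cite[Appendix A]{Chen}. The mean value does not depend on the generic positions of the additional branch points, so we can distribute them uniformly. The resulting measure on covers is ${\rm SL}_2(\Z)$-invariant. Normalize the area and average over ${\rm SL}_2(\R)/{\rm SL}_2(\Z)$. We get ${\rm SL}_2(\R)$-invariant probability measures, which converge to the Masur--Veech measure by the equidistribution of lattice points.

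Let us count only the cylinders of one type, separating or not, whose holonomy is twice a primitive vector of $\Z[i]$. By Siegel's formula for primitive vectors, the constant for this count is $1/(4\zeta(2))$ times the mean total height of such horizontal cylinders. The height of a cylinder differs from the number of its rings by $O(1)$. The probability that a horizontal cylinder of circumference $2$ exists tends to zero, because such surfaces leave every compact set. So in the limit we can replace the total height by the number of rings.

Now cut the surface along the core curve of a cylinder. The differential is not a square on any of the pieces: by Stokes' theorem this is impossible for a piece with one boundary circle, and for a piece with two circles the original differential would be a square. Triangulate a piece. Since it has nontrivial linear holonomy, the triangle relations impose a single condition on the boundary periods, namely that their sum is divisible by $2$. The generic positions of the branch points cancel in this condition. Thus the holonomy of the core curve ranges over $\Z[i]$ in the nonseparating case, and over $2\Z[i]$ in the separating case. It is twice a primitive vector with the frequencies $1/(4\zeta(2))$ and $1/\zeta(2)$ respectively.

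The number of saddle connections of length at most one is uniformly integrable with respect to all ${\rm SL}_2(\R)$-invariant probability measures on a stratum of Abelian differentials \cite{EM,Doz}. Applied to the orientation double covers, this allows us to pass to the limit. The two types of cylinders therefore contribute to $\carea$ the limits of the mean values of $r_{\rm ns}$ and of $r_{\rm sep}/4$.
\end{proof}

In the Frobenius formula, the covers of a neighborhood of the top edge are counted by
\[
\sum_\lambda\sqrt{w(\lambda)}\,s_\lambda=\exp\sum_{n\geq1}\frac{p_n^2}{2n},
\]
and a ring corresponds to the term $p_2^2/4$. Hence marking a ring amounts to the insertion of $\alpha^2/4$, where $\alpha=p_2^\perp$. Each factor $\alpha$ creates one boundary circle of the surface cut along the ring.

Let $\psi_s$ and $\psi_s^*$ be the charged fermions which add and remove the point $s$ of a Maya diagram. Then $\alpha=\sum_s\psi_{s-2\hbar}\psi_s^*$. Put
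\[
\langle w|=\sum_S\sqrt{w(S)}\,\langle S|,\qquad\alpha_j(S)=\frac{\langle w|\alpha^j|S\rangle}{\sqrt{w(S)}}.
\]
Let $[\cdot]$ and $[\cdot]_\ab$ be the normalized averages with the additional weights $Ge^{H/\hbar}$ and $e^{2H/\hbar}$. The connected covers with a marked ring are counted by $[\alpha_2]/4$, and those with a marked separating ring by $[\alpha_1]^2/4$. The covers which lift to the torus have only nonseparating rings. They contribute $[n_2]_\ab/4$, where $n_2(S)=\langle S|\alpha^*\alpha|S\rangle$ is the number of removable dominoes. By Lemma \ref{Lring},
\be\label{Cstart}
2C=\lim_{\hbar\to0}\Big(\frac{[\alpha_2]-[n_2]_\ab}4-\frac3{16}[\alpha_1]^2\Big).
\ee

\subsection{Comparison with the charge}
The operator $\alpha$ turns out to behave almost as the charge $N$, whose averages we already know. Let
\[
D(V)=\sum_{s\in\LL}\nu(s)\big(1-\nu(s-2\hbar)\big)
\]
be the Abelian average of $n_2$ in the potential $V$. Let $\p_c$ be the derivative along the shift $V\mapsto V-c$. We use the functional \eqref{E}.

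\begin{lemma}\label{Lalpha}
For any polynomial $\theta(\bar\xi)$
\[
\cE(\alpha_1\theta)=2\p_c\cE(\theta)+o(1),\qquad\cE(\alpha_2\theta)=\big(D(V)+4\p_c^2\big)\cE(\theta)+o(1).
\]
\end{lemma}

\begin{proof}
The shift of $V$ multiplies $W(S)$ by $e^{cN/2}$. Put $N_0=\sum_s(\psi_s\psi_s^*-\nu(s))$ and $D_0=\sum_s\nu(s)(1-\nu(s))$. Differentiating \eqref{E}, we get
\be\label{charge}
\cE(N_0\theta)=2\p_c\cE(\theta),\qquad\cE(N_0^2\theta)=(2D_0+4\p_c^2)\cE(\theta).
\ee
So it is enough to compare $\alpha$ with $N_0$. We do this for the coefficients of $\theta=\prod R(u_i)/R(v_i)$.

The sign of $R_S(s)$ is the fermionic sign of $\psi_s|S\rangle$. Hence, by \eqref{add}, the matrix element of a product of fermions between $\langle w|$ and $|S\rangle$, divided by $\sqrt{w(S)}$, is obtained from
\[
\prod_iR_S(x_i)^{e_i}\prod_{i<j}\Big(\frac{x_i-x_j}{2\hbar}\Big)^{e_ie_j}
\]
in the following way. The number $e_i=\pm1$ is the change of $\deg S$ caused by the $i$th fermion. Going from right to left, for $\psi_s$ we take $\pi^{-1/2}$ times the value at $x_i=s$, and for $\psi_s^*$ we take $\pi^{1/2}/2\hbar$ times the residue. After the averaging with $\theta$, formula \eqref{Giam} becomes Wick's theorem with the contraction $K_1$ and the external points $u_i,v_i$. The mixed factors of the Cauchy determinant contribute $\prod_j\big(\frac{x_i-v_j}{x_i-u_j}\big)^{e_i}$ for each fermion. We include them in the contractions. Their coefficients are polynomials in $x_i$, and in a contraction of two fermions they cancel on the diagonal.

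Let us describe the contractions. The matrix \eqref{bK} satisfies ${\bf K}(x,u)=-{\rm adj}\,{\bf K}(u,x)$. Hence ${\bf H}=T(u)^{-1}{\bf K}(u,x)T(x)$ is holomorphic outside $\Omega$, apart from the polar part ${\rm Id}/(u-x)$. By Lemma \ref{LRH}, the function $(u-x){\bf H}\,(1+a(u))/(1+a(x))$ is polynomially bounded on $\p\Omega\times\p\Omega$, uniformly in $\hbar$. By the Phragm\'en--Lindel\"of principle and the Cauchy estimates, the same holds for real $u,x$, together with all derivatives. The same argument applies in one variable, when the other point is external. Now
\[
K_1(u,x)=\frac1{1+a(x)^2}\begin{pmatrix}1&a(u)/\kappa(u)\end{pmatrix}{\bf H}(u,x)\begin{pmatrix}1\\a(x)\kappa(x)\end{pmatrix}.
\]
Taking the values and the residues, we find the nonzero contractions. For $s,s'$ of the same class they are
\[
\langle\psi_s\psi_{s'}^*\rangle=\nu(s)\delta_{s,s'}+\hbar k(s,s'),\qquad\langle\psi_{s'}^*\psi_s\rangle=\delta_{s,s'}-\langle\psi_s\psi_{s'}^*\rangle.
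\]
For different classes they are
\[
\langle\psi_s\psi_{s'}\rangle=\frac{2\hbar}\pi\frac{k_1(s,s')}{s-s'},\qquad\langle\psi_s^*\psi_{s'}^*\rangle=-\frac{2\hbar}\pi\frac{k_2(s,s')}{s-s'},
\]
with $k_1(s,s)=1-\nu(s)$ and $k_2(s,s)=\nu(s)$. A contraction with an external point has the form $\hbar^{1/2}k(s)$. For fixed classes, all the functions $k,k_1,k_2$ are smooth. Uniformly in $\hbar$, they and their derivatives are bounded by a polynomial times $(1+a^2)^{-1/2}$ for each $\psi$ and $a(1+a^2)^{-1/2}$ for each $\psi^*$. So every bilinear comes with a factor $O(e^{-|s|/3})$.

We can now compare the Wick expansions term by term. The $\delta$-term of the self-contraction is absent both for $\alpha$ and for $N_0$. In a term with at most one $\delta$ or one denominator $s-s'$, replacing $\psi_{s-2\hbar}$ by $\psi_s$ changes the sum by $O(\hbar|\log\hbar|)$. This proves the first formula.

For the second formula two terms remain. The product of two $\delta$-terms equals $D_0$ for $N_0^2$ and vanishes for $\alpha^2$. For the terms with two denominators, the difference between $\alpha^2$ and $N_0^2$ is
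\[
\frac{4\hbar^2}{\pi^2}\sum_{\eps(s)\neq\eps(s')}\frac{\big(k_1(s-2\hbar,s'-2\hbar)-k_1(s,s')\big)k_2(s,s')}{(s-s')^2}.
\]
The numerator and its derivatives are $O(\hbar)$, so we can put $s'=s$ in it with the error $o(1)$. As the sum of $j^{-2}$ over all odd integers is $\pi^2/4$, we get $D(V)-D_0+o(1)$. Altogether,
\[
\cE(\alpha_2\theta)=\cE(N_0^2\theta)+\big(D(V)-2D_0\big)\cE(\theta)+o(1),
\]
and \eqref{charge} completes the proof.
\end{proof}

\subsection{Closed formula}
Let $F(b,c)$ be the right hand side of \eqref{main} after the substitution
\[
\rho(y)\mapsto\rho(y)+\frac b2\rho''(y),\qquad\sigma(y)\mapsto\sigma(y-c)
\]
in \eqref{saddle}--\eqref{main}.

\begin{theorem}\label{T2}
The area Siegel--Veech constants of all strata of quadratic differentials are given by
\be\label{SV}
C=\left(\frac{\p F}{\p b}+\frac{\p^2F}{\p c^2}+\frac12\Big(\frac{\p F}{\p c}\Big)^2\right)\Big|_{b=c=0}.
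\ee
\end{theorem}

\begin{proof}
Let $\mu$ be a formal parameter with $\mu^2=0$. We repeat the proof of Theorem \ref{T1} with the factors $1+\mu\alpha_2$ and $1+2\mu n_2$ inserted in the two averages of \eqref{start}. By Lemma \ref{Lalpha}, in both of them $P$ is replaced by $P+2\mu\hbar D$, so the terms of order $\hbar^{-1}$ cancel again. In addition, $\cE$ is replaced by $(1+4\mu\p_c^2)\cE$.

In the limit $\hbar D\to\int\nu(1-\nu)dx=\p_c^2P$. Hence the change of $P$ replaces $\rho$ by $\rho+2\mu\rho''$, that is, $b=4\mu$. By Proposition \ref{Pav}, the shift of $V$ acts on the limit of $\cE$ as the shift of $\sigma$. The critical point and the determinant do not involve $\sigma$. The coefficient of $\mu$ therefore gives
\[
[\alpha_2]-[n_2]_\ab\to8\p_bF+4e^{-2F}\p_c^2e^{2F}=8\p_bF+8\p_c^2F+16(\p_cF)^2.
\]
In the same way, the insertion of $1+\mu\alpha_1$ gives $[\alpha_1]\to4\p_cF$. It remains to substitute these limits into \eqref{Cstart}.
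\end{proof}

For a connected stratum, the Eskin--Kontsevich--Zorich formula \cite{EKZ} reads
\[
\lambda_1^++\dots+\lambda_g^+=\frac1{24}\sum_i\Big(k_i-\frac4{k_i}\Big)+\frac{\pi^2}3\carea.
\]
So Theorems \ref{T1} and \ref{T2} give this sum of the Lyapunov exponents in a closed form. For the strata $\cQ(-1^4)$, $\cQ(2,-1^2)$, $\cQ(2^2)$, $\cQ(5,-1)$ and $\cQ(8)$, formula \eqref{SV} yields
\[
\pi^2\carea=\tfrac32,\quad\tfrac{15}8,\quad\tfrac94,\quad\tfrac{15}7,\quad\tfrac{12}5,
\]
in agreement with the known values \cite{G1}.

\begin{remark}
For a disconnected stratum our formulas give the total volume and the volume-weighted Siegel--Veech constant. The hyperelliptic components can be subtracted with the help of \cite{AEZ}. We do not separate the non-hyperelliptic components of the finitely many exceptional strata.
\end{remark}

\begin{thebibliography}{BKMM07}

\bibitem[AEZ16]{AEZ} J.~Athreya, A.~Eskin, and A.~Zorich. Right-angled billiards and volumes of moduli spaces of quadratic differentials on $\mathbb{CP}^1$. {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 49, 2016.

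\bibitem[Ale23]{A} A.~Alexandrov. Generalized Br\'ezin--Gross--Witten tau-function as a hypergeometric solution of the BKP hierarchy. {\em Adv. Math.}, 412, 2023.

\bibitem[BKMM07]{BKMM} J.~Baik, T.~Kriecherbauer, K.~McLaughlin, and P.~Miller. {\em Discrete orthogonal polynomials: asymptotics and applications}. Princeton University Press, 2007.

\bibitem[Bor00]{Bor} A.~Borodin. Riemann--Hilbert problem and the discrete Bessel kernel. {\em Int. Math. Res. Not.}, 2000.

\bibitem[BS06]{BS} A.~Borodin and E.~Strahov. Averages of characteristic polynomials in random matrix theory. {\em Comm. Pure Appl. Math.}, 59, 2006.

\bibitem[BW23]{BW} G.~Borot and R.~Wulkenhaar. A note on BKP for the Kontsevich matrix model with arbitrary potential. arXiv:2306.01501.

\bibitem[Che11]{Chen} D.~Chen. Square-tiled surfaces and rigid curves on moduli spaces. {\em Adv. Math.}, 228, 2011.

\bibitem[CMS23]{CMS} D.~Chen, M.~M\"oller, and A.~Sauvaget. Masur--Veech volumes and intersection theory: the principal strata of quadratic differentials. {\em Duke Math. J.}, 172, 2023.

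\bibitem[CMSZ20]{CMSZ} D.~Chen, M.~M\"oller, A.~Sauvaget, and D.~Zagier. Masur--Veech volumes and intersection theory on moduli spaces of Abelian differentials. {\em Invent. Math.}, 222, 2020.

\bibitem[CMZ18]{CMZ} D.~Chen, M.~M\"oller, and D.~Zagier. Quasimodularity and large genus limits of Siegel--Veech constants. {\em J. Amer. Math. Soc.}, 31, 2018.

\bibitem[DFIZ93]{DFIZ} P.~Di~Francesco, C.~Itzykson, and J.-B. Zuber. Polynomial averages in the Kontsevich model. {\em Comm. Math. Phys.}, 151, 1993.

\bibitem[DGY25]{DGY} E.~Duryev, E.~Goujard, and I.~Yakovlev. Volumes of odd strata of quadratic differentials. arXiv:2502.13121.

\bibitem[DGZZ21]{DGZZ} V.~Delecroix, E.~Goujard, P.~Zograf, and A.~Zorich. Masur--Veech volumes, frequencies of simple closed geodesics, and intersection numbers of moduli spaces of curves. {\em Duke Math. J.}, 170, 2021.

\bibitem[Doz19]{Doz} B.~Dozier. Convergence of Siegel--Veech constants. {\em Geom. Dedicata}, 198, 2019.

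\bibitem[DZ93]{DZ} P.~Deift and X.~Zhou. A steepest descent method for oscillatory Riemann--Hilbert problems. {\em Ann. of Math.}, 137, 1993.

\bibitem[EKZ14]{EKZ} A.~Eskin, M.~Kontsevich, and A.~Zorich. Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow. {\em Publ. Math. IH\'ES}, 120, 2014.

\bibitem[EM01]{EM} A.~Eskin and H.~Masur. Asymptotic formulas on flat surfaces. {\em Ergodic Theory Dynam. Systems}, 21, 2001.

\bibitem[EO01]{EO1} A.~Eskin and A.~Okounkov. Asymptotics of numbers of branched coverings of a torus and volumes of moduli spaces of holomorphic differentials. {\em Invent. Math.}, 145, 2001.

\bibitem[EO06]{EO2} A.~Eskin and A.~Okounkov. Pillowcases and quasimodular forms. In {\em Algebraic geometry and number theory}, Progr. Math. 253. Birkh\"auser, 2006.

\bibitem[EOP08]{EOP} A.~Eskin, A.~Okounkov, and R.~Pandharipande. The theta characteristic of a branched covering. {\em Adv. Math.}, 217, 2008.

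\bibitem[GM18]{GM} E.~Goujard and M.~M\"oller. Pillowcase covers: counting Feynman-like graphs associated with quadratic differentials. arXiv:1809.05016.

\bibitem[Gou15]{G1} E.~Goujard. Siegel--Veech constants for strata of moduli spaces of quadratic differentials. {\em Geom. Funct. Anal.}, 25, 2015.

\bibitem[Gou16]{G2} E.~Goujard. Volumes of strata of moduli spaces of quadratic differentials: getting explicit values. {\em Ann. Inst. Fourier}, 66, 2016.

\bibitem[Kaz19]{Kaz} M.~Kazarian. Recursion for Masur--Veech volumes of moduli spaces of quadratic differentials. arXiv:1912.10422.

\bibitem[MP26]{MP} M.~M\"oller and M.~Prado. Completed volumes and the DR-cycle. arXiv:2605.27611.

\bibitem[RZ26]{RZ} K.~Rafi and A.~Zorich. Asymptotics of Masur--Veech volume of strata of quadratic differentials with many simple poles. arXiv:2610.28963.

\bibitem[Sau18]{Sau} A.~Sauvaget. Volumes and Siegel--Veech constants of $\mathcal H(2g-2)$ and Hodge integrals. {\em Geom. Funct. Anal.}, 28, 2018.

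\end{thebibliography}

\end{document}
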